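\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm}

\newcommand{\z}{{\bf Z}}
\newcommand{\zp}{{\bf Z}_p}
\newcommand{\qp}{{\bf Q}_p}
\newcommand{\fp}{{\bf F}_p}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\dif}{\mathfrak{D}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem*{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Determination of $p$-adic Fields from Their Perfectoid Extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  Let $K$ and $K'$ be finite extensions of $\qp$.  We prove that an
  isomorphism between their absolute Galois groups, or between the maximal
  pro-$p$ quotients of these groups, comes from an isomorphism of fields as
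  soon as it carries perfectoid extensions to perfectoid extensions.  The
  same criterion applies to any continuous homomorphism that is nontrivial
  on wild inertia.  The proof rests on a uniform bound for the conductors
  of Galois representations over $\fp[[t]]$ whose conductor is finite.
\end{abstract}

\section{Introduction} \label{intro}

We study continuous homomorphisms between Galois groups of $p$-adic fields,
by which we mean finite extensions of $\qp$ for a fixed prime $p$.  We ask
how much must be known about conductors in order to recognize the
homomorphisms that come from embeddings of fields.  We show that it is
enough to know which infinite extensions have finite conductor.

Certain conductors are dictated by the structure of the Galois group.
Sharifi \cite{sharifi} computed those of the cyclic Kummer extensions of
$E(\mu_{p^n})$ that are Galois over an unramified extension $E$ of $\qp$,
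for $p$ odd.  Outside of two eigenspaces, his answer depends only on the
Galois module in question.  In general, however, the absolute Galois group
$G_K$ of a $p$-adic field does not determine $K$ \cite{yamagata, jr}, and
its maximal pro-$p$ quotient $G_K(p)$ is free of rank $[K:\qp]+1$ whenever
$\mu_p \not\subset K$.  On the other hand, Mochizuki \cite{mochizuki}
proved that an isomorphism $G_K \to G_{K'}$ which preserves each of the
ramification groups in the upper numbering comes from an isomorphism of
fields.

We write $G_K^v$ for these ramification groups and $e_K$ for the absolute
ramification index of $K$.  For a continuous homomorphism $\rho$ defined on
$G_K$, we normalize the conductor as
\[
  c(\rho) = \inf \{ v/e_K \mid v > 0,\ \rho(G_K^v) = 1 \} \in [0,\infty].
\]
Thus a ramified character of $p$-power order has conductor $e_K c + 1$ in
the usual sense.  An algebraic extension of $K$ has \emph{finite conductor}
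if it is fixed by some $G_K^v$.  The remaining extensions are the deeply
ramified extensions of Coates and Greenberg \cite[\S 2]{cg}.  They are
exactly those with perfectoid completion (see \cite[\S 6.6]{gr} and
\cite[Remark 3.3]{scholze}), and we call them \emph{perfectoid}.  We shall
prove the following in Section \ref{homs}.

\begin{main}
  Let $K$ and $K'$ be $p$-adic fields, and let $G' = \Gal(\Omega'/K')$,
  where $\Omega'$ is the algebraic closure or the maximal pro-$p$ extension
  of $K'$.  For a continuous homomorphism $\alpha \colon G_K \to G'$ that
  is nontrivial on wild inertia, the following are equivalent.
  \begin{enumerate}
    \item[a.] There is a $\qp$-embedding $\sigma \colon \Omega' \to \bar K$
    with $\sigma \circ \alpha(g) = g \circ \sigma$ for all $g \in G_K$.
    \item[b.] For every $v$, there exists $u$ with
    $\alpha(G_K^u) \subseteq (G')^v$.
    \item[c.] A closed subgroup $H$ of $G'$ has perfectoid fixed field
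    whenever $\alpha^{-1}(H)$ does.
  \end{enumerate}
\end{main}

In particular, $K$ is determined by the group $G_K(p)$ together with the
set of closed subgroups whose fixed fields are perfectoid.  Note that (b)
imposes no relation between $u$ and $v$, and that $\alpha$ is not assumed
to be either injective or open.

Mochizuki's theorem was extended to pro-$p$ quotients and to local fields
of characteristic $p$ by Abrashkin \cite{abr1, abr2}, and to solvable
quotients by Hyeon \cite{hyeon}.  Murotani \cite{murotani} has studied
general perfect residue fields.  These works use the ramification
filtration with its exact numbering.  The criteria closest to ours are those
of Mochizuki \cite[\S 3]{topics} and Hoshi \cite{hoshi}.  Mochizuki allows
an isomorphism to distort the unit filtrations of all finite extensions by a
uniformly bounded amount (``uniform torality''), and Hoshi treats open
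homomorphisms that preserve Hodge--Tate representations.  Condition (b)
contains no evident uniformity, and $p$-adic representations cannot detect
it.  Indeed, by Sen's theorem \cite{sen}, a $p$-adic representation has
finite conductor exactly when it is finite on inertia, and every isomorphism
$G_K \to G_{K'}$ preserves this property.

We use representations over $\fp[[t]]$ instead.  In Section \ref{families},
we show that every character of $p$-power order with $c < 1/12$ factors
through a representation into $GL_2(\fp[[t]])$ of finite conductor.  In
Section \ref{bound}, we show that any representation into $GL_2(\fp[[t]])$
of finite conductor has $c \le 5$, whatever the base field.  As in
\cite[\S 2]{sharifi}, the estimate comes from following the powers of
$\gamma-1$ along a filtration, where $\gamma$ generates the Galois group of
a totally ramified tower.  Together, the two results turn (b) into a uniform
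estimate of the kind considered by Mochizuki, and we then recover the field
structure from theorems of Tate.

\section{Conductors in characteristic $p$} \label{charp}

We first recall two facts about a finite separable extension $L/E$ of local
fields of any characteristic (see \cite[IV]{serre} and \cite[\S 1]{win}).
For $v \ge 0$, we have
\begin{equation} \label{herbrand}
  G_L^{\psi_{L/E}(v)} = G_L \cap G_E^v, \qquad
  \psi_{L/E}(v) = \int_0^v [G_E^0 : G_L^0 G_E^u] \, du.
\end{equation}
In particular, finiteness of a conductor is unaffected by a finite extension
of the base.  Secondly, if $b \ge 0$ and $G_E^v$ fixes $L$ for all $v > b$,
then the different satisfies
\begin{equation} \label{different}
  \nu_E(\dif_{L/E}) \le b+1,
\end{equation}
where $\nu_E$ extends the normalized valuation of $E$.

Now let $X = k((x))$ with $k$ a finite field of characteristic $p$, and let
$\nu$ be the valuation on $X^{\sep}$ with $\nu(x) = 1$.  For $j \ge 0$, any
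$a \in X^{\sep}$ has a unique expression $a = \sum_{i=0}^{p^j-1} x^i
a_i^{p^j}$ with $a_i \in X^{\sep}$, and we set
\[
  \nu_j(a) = \min_i \nu(x^i a_i^{p^j}).
\]
The function $\nu_j$ satisfies the ultrametric inequality, and
\begin{equation} \label{nuj}
  \nu_j(h a^{p^j}) = \nu(h) + p^j \nu(a)
\end{equation}
for $h \in X$ and $a \in X^{\sep}$.  The following lemma is a form of the
principle, found in \cite{deligne} and \cite{as}, that the conductor
measures the radius of the discs over which a cover splits.

\begin{lemma} \label{criterion}
  Let $\kappa \ge 0$ and $a \in X^{\sep}$.  If $\nu_j(a) + \kappa p^j$ is
  bounded below as $j$ varies, then $G_X^v$ fixes $a$ for all $v > p\kappa$.
\end{lemma}

\begin{proof}
  By Hensel's lemma, the substitution $x \mapsto x(1+z)$ extends uniquely to
  a ring homomorphism $\tau \colon X^{\sep} \to X^{\sep}[[z]]$ that is the
  identity modulo $z$.  It commutes with $G_X$.  Call an element good if its
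  image under $\tau$ converges on the disc $\nu(z) > p\kappa$.  The good
  elements form a $G_X$-stable $X$-subalgebra of $X^{\sep}$, hence a Galois
  extension of $X$.  We have
  \[
    \tau(a) \equiv \sum_i x^i (1+z)^i a_i^{p^j} \mod z^{p^j}.
  \]
  Taking $p^{j-1} \le N < p^j$, we see that the coefficient of $z^N$ in
  $\tau(a)$ has valuation at least $-p\kappa N - O(1)$.  So $a$ is good.

  Let $Z/X$ be a finite Galois extension consisting of good elements, and
  suppose that its largest upper break $u$ exceeds $p\kappa$.  Write $Z =
  k'((\pi))$ and $x = f(\pi)$ with $f \in k'[[T]]$.  Let $I$ be the inertia
  group, let $g_0 \ne 1$ lie in the last nontrivial ramification group, and
  set $r = \nu(g_0\pi - \pi)$.  By Weierstrass preparation, $f(T)-x$ is the
  product of a unit of $k'[[x,T]]$ and the polynomial
  \[
    P(x,T) = \prod_{g \in I} (T - g\pi) \in k'[[x]][T].
  \]
  Hence the Gauss valuation of $h(T) = x^{-1}f(\pi+T) - 1$ on the closed
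  disc $\nu(T) \ge r$ is
  \[
    \sum_{g \in I} \min\{\nu(g\pi-\pi), r\} - 1 = u,
  \]
  the equality being \cite[IV.3, Lemma 3]{serre}.

  Let $\Pi(z) = \tau(\pi)$.  Since $P(f(T),T) = 0$, the series $\pi+T$ and
  $\Pi(h(T))$ are both roots of $P(x(1+h(T)), \,\cdot\,)$.  Both have the
  simple root $\pi$ of $P(x,\,\cdot\,)$ as constant term, so they are equal.
  As $\pi$ is good and $u > p\kappa$, we may evaluate this identity at $T =
  g_0\pi-\pi$, where $h$ vanishes.  We obtain $g_0\pi = \pi$, a
  contradiction.
\end{proof}

For a ring $B$ of characteristic $p$, we let $\varphi$ denote the
endomorphism of $B[[t]]$ that raises coefficients to the $p$th power and
fixes $t$.  For a series over $X^{\sep}$, we set
\[
  w\Bigl(\sum_d a_d t^d\Bigr) = \inf_d \nu(a_d),
\]
and for a vector or matrix we take the minimum over the entries.  We call
the series bounded if $w > -\infty$.  On bounded series, $w$ is a valuation,
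since it is the limit of the Gauss valuations $\inf_d (\nu(a_d) + \epsilon
d)$ as $\epsilon \to 0^+$.

\section{Characters of small conductor} \label{families}

The goal of this section is the construction of enough representations of
finite conductor.

\begin{proposition} \label{exist}
  Let $K$ be a $p$-adic field, and let $\chi \colon G_K \to \z/p^r\z$ be a
  character with $c(\chi) < 1/12$.  Then there is a continuous
  representation $\rho \colon G_K \to GL_2(\fp[[t]])$ with pro-$p$ image
  such that $c(\rho) \le 1$ and $\ker \rho \subseteq \ker \chi$.
\end{proposition}

\begin{proof}
  Let $e = e_K$, let $k$ be the residue field of $K$, and let $X = k((x))$.
  As $\oo_K/p \cong k[x]/x^e$, Deligne's theorem \cite{deligne} gives an
  isomorphism $G_K/G_K^e \cong G_X/G_X^e$ that respects the upper numbering.
  We may therefore view $\chi$ as a character of $G_X$ which is trivial on
  $G_X^v$ for all $v > b$, where $b$ is an integer with $0 \le b < e/12$.
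  It suffices to construct $\rho$ on $G_X/G_X^e$.

  By the conductor formula of Artin--Schreier--Witt theory \cite{bry}, there
  is a Witt vector $a = (a_0,\ldots,a_{r-1})$ over $X$ with
  $p^{r-1-i}\nu(a_i) \ge -b$ such that $\chi(g) = gA - A$, where $A \in
  W_r(X^{\sep})$ satisfies $FA - A = a$.  Set $m = p^{r-1}+1$, and let $E$
  be the Artin--Hasse exponential.  For any $\fp$-algebra $B$, the formula
  \[
    \mathcal{E}(z_0,\ldots,z_{r-1}) = \prod_{i=0}^{r-1} E(z_i t^{p^i})
  \]
  defines a homomorphism $W_r(B) \to (B[t]/t^m)^{\times}$ with
  $\mathcal{E} \circ F = \varphi \circ \mathcal{E}$.  It is injective on
  $W_r(\fp) = \z/p^r\z$, since $E(t)$ has order $p^r$ modulo $t^m$.

  The coefficient of $t^d$ in $\mathcal{E}(a)^{\pm 1}$ has valuation at
  least $-db/p^{r-1}$.  So the polynomials $h$ and $h'$ of degree less than
  $m$ which represent $\mathcal{E}(a)$ and $\mathcal{E}(a)^{-1}$ have
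  $w \ge -b$.  As in Whitehead's lemma, set
  \[
    \Phi = \begin{pmatrix} h & hh'-1 \\ 1-hh' & h'(2-hh') \end{pmatrix}.
  \]
  Then $\det \Phi = 1$ and $w(\Phi^{\pm 1}) \ge -3b$.  Moreover,
  $\Phi \equiv \mathrm{diag}(h,h') \bmod t^m$, and in particular $\Phi
  \equiv 1 \bmod t$.

  For a matrix $Y = \sum Y_d t^d$ with $Y_0 = 1$, the equation
  $\varphi(Y) = \Phi Y$ amounts to the Artin--Schreier equations
  \begin{equation} \label{recursion}
    \varphi(Y_d) - Y_d = \sum_{i<d} \Phi_{d-i} Y_i.
  \end{equation}
  The solution $\mathrm{diag}(\mathcal{E}(A),\mathcal{E}(A)^{-1})$ modulo
  $t^m$ therefore extends to a solution $Y \in GL_2(X^{\sep}[[t]])$.  The
  matrix $\rho(g) = Y^{-1}g(Y)$ is fixed by $\varphi$, so $\rho$ is a
  continuous homomorphism $G_X \to GL_2(\fp[[t]])$.  We have
  \[
    \rho(g) \equiv \mathrm{diag}(E(t)^{\chi(g)}, E(t)^{-\chi(g)}) \mod t^m.
  \]
  Thus $\rho$ has pro-$p$ image, and $\ker\rho \subseteq \ker\chi$.

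  Induction on \eqref{recursion} shows that $w(Y) \ge -3b/(p-1)$.  Since
  \[
    Y = \Phi^{-1} \varphi(\Phi)^{-1} \cdots \varphi^{j-1}(\Phi)^{-1}
    \varphi^j(Y),
  \]
  it follows from \eqref{nuj} that every entry of every $Y_d$ has $\nu_j \ge
  -6bp^j/(p-1)$.  By Lemma \ref{criterion}, $\rho$ is trivial on $G_X^v$ for
  $v > 6bp/(p-1)$.  As $6bp/(p-1) \le 12b < e$, we are done.
\end{proof}

We remark that an element of finite $p$-power order in $GL_2(\fp[[t]])$ has
order at most $p$.  So $\rho$ is infinite on inertia as soon as $\chi$ has
order at least $p^2$ on inertia.  By Sen's theorem, no $p$-adic
representation of finite conductor behaves in this way.

\section{A bound for finite conductors} \label{bound}

We devote this section to the following result.

\begin{theorem} \label{gap}
  Let $K$ be a $p$-adic field, and let $\rho \colon G_K \to GL_n(\fp[[t]])$
  be a continuous representation.  If $c(\rho)$ is finite, then
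  \[
    c(\rho) \le 2 \lceil \log_p n \rceil + 3.
  \]
\end{theorem}

A finite tame extension of $K$ does not change $c(\rho)$.  We may therefore
assume that $K$ contains $\mu_p$, as well as all of the finitely many
$p$-power roots of unity in its maximal unramified extension.  Set $e = e_K$
and $s = pe/(p-1)$, which is now an integer.  Let $U_i$ denote the $i$th
unit group of $K$.

\begin{lemma} \label{tower}
  There is a totally ramified $\zp$-extension $K_\infty/K$ whose Galois
  group $\Gamma$ satisfies $\Gamma^s = \Gamma$ and $\Gamma^v = p^j\Gamma$
  for $j \ge 1$ and $s + (j-1)e < v \le s + je$.  Its Herbrand function
  $\psi$ satisfies $\psi(s+je) = p^j s$ for $j \ge 0$.
\end{lemma}

\begin{proof}
  Choose $\xi \in U_s$ such that $K(\xi^{1/p})$ is the unramified extension
  of degree $p$.  Our assumption on roots of unity shows that $\xi$ is not a
  $p$th power in the free $\zp$-module $U_1/\mu_{p^\infty}(K)$.  Hence there
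  is a continuous homomorphism $K^{\times} \to \zp$ taking $\xi$ to $1$.
  Let $K_\infty$ be the corresponding extension.  The group $\Gamma^v$ is
  the image of $U_{\lceil v \rceil}$, and $U_i^p = U_{i+e}$ for $i > s-e$.
  This gives the first statement, and then
  $\psi(s+je) = s + e(p + \cdots + p^j) = p^j s$.
\end{proof}

Let $X = k((x))$ be the field of norms of $K_\infty/K$.  We recall the
following from \cite[\S 3]{win}.  The group $G_K$ acts on $X^{\sep}$,
preserving $\nu$, and this action identifies $G_{K_\infty}$ with $G_X$ in
such a way that
\begin{equation} \label{fon}
  G_X^{\psi(v)} = G_X \cap G_K^v.
\end{equation}
Let $N$ be a finite extension of $K_\infty$ that is Galois over $K$, and let
$Z$ be the corresponding extension of $X$, with uniformizer $\pi$.  For
$v > 0$, an element $g$ of the inertia group of $N/K$ lies in $\Gal(N/K)^v$
if and only if
\begin{equation} \label{lower}
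  \nu_Z(g\pi/\pi - 1) \ge \psi_{Z/X}(\psi(v)).
\end{equation}
In particular, if $\gamma$ is a topological generator of $\Gamma$, then
$\eta_j = \gamma^{p^j}(x)/x - 1$ has $\nu(\eta_j) = p^j s$.

Let $X_m$ be the extension of $X$ cut out by $\rho$ modulo $t^m$, so that
$X_0 = X$, and let $X_\infty = \bigcup X_m$.  Set $b = \psi(e\,c(\rho))$.
By \eqref{fon}, the upper breaks of $X_m/X$ are at most $b$.  The number $b$
will enter only into convergence statements, and not into the final bound.

Let $S$ and $R$ be the rings of bounded power series in $t$ over $X_\infty$
and $X$, respectively.  Let $Q$ be the fraction field of $R = k[[x,t]][1/x]$.
On $Q$, the valuation $w$ is discrete with uniformizer $x$, and we write
$\oo$ for its valuation ring.  We let $g \in G_K$ act on $S^n$ by
$y \mapsto \rho(g)g(y)$, which preserves $w$, and we define
\[
  D = (S^n)^{G_X}, \qquad M = QD \subseteq (\mathrm{Frac}\, S)^n.
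\]
The group $\Gamma$ acts semilinearly on $D$ and $M$, and $\varphi$ preserves
$D$.

\begin{lemma} \label{basis}
  There exist $y_1,\ldots,y_n \in D$ with $\det(y_1,\ldots,y_n) \neq 0$.
  The space $M$ has dimension $n$ over $Q$.  For any $Q$-basis of $M$, the
  function $w$ on $M - \{0\}$ differs by a bounded amount from the minimum
  of the valuations of the coordinates.
\end{lemma}

\begin{proof}
  The trace carries the inverse different onto the ring of integers.  By
  transitivity of differents and \eqref{different}, we may thus choose $a_m
  \in X_m$ with
  \[
    a_0 = 1, \qquad \Tr_{X_{m+1}/X_m}(a_{m+1}) = a_m, \qquad
    \nu(a_m) \ge -\nu(\dif_{X_m/X}) \ge -b-1.
  \]
  By Hilbert's Theorem 90, there is a basis $\xi_1,\ldots,\xi_n$ of $X_1^n$
  that is fixed by $G_X$ modulo $t$.  For $m \ge 1$, the sums
  \[
    \sum_{g \in \Gal(X_m/X)} \rho(g) g(a_m \xi_i) \mod t^m
  \]
  are compatible and uniformly bounded.  They define $y_i \in D$ with $y_i
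  \equiv \xi_i \bmod t$, which proves the first statement.

  The same construction for the dual representation gives vectors
  $y_1^*,\ldots,y_n^*$.  Pairing with these embeds $D$ in $R^n$, since
  $S^{G_X} = R$.  Hence $\dim_Q M = n$.  Any $Q$-basis of $M$ then has
  nonzero determinant in the valued field $\mathrm{Frac}\, S$, and the last
  statement follows from Cramer's rule.
\end{proof}

Let $\nabla$ be the extension to $X^{\sep}$ of the derivation $x\,d/dx$.  If
$\pi$ is a uniformizer of $X_m$, then $dx/d\pi$ generates $\dif_{X_m/X}$.
It follows that $\nu(\nabla a) \ge \nu(a) - b - 1$ for $a \in X_\infty$.
Acting on coefficients, $\nabla$ therefore preserves $S$, $D$ and $M$.

Set $\delta = \gamma - 1$, and note that $\delta^{p^j} = \gamma^{p^j}-1$ in
characteristic $p$.  By Taylor expansion, we have
\begin{equation} \label{taylor}
  w(\delta^{p^j} a) \ge w(a) + p^j s, \qquad
  w(\delta^{p^j} a - \eta_j \nabla a) \ge w(a) + 2p^j s
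\end{equation}
for $a \in X$, hence for $a \in R$, and hence for $a \in Q$.

\begin{lemma} \label{limit}
  Let $y \in M$.  Then $\eta_j^{-1} \delta^{p^j} y$ converges to $\nabla y$
  as $j \to \infty$, and $w(\delta^N y) - Ns$ is bounded below for $N \ge 0$.
\end{lemma}

\begin{proof}
  Let $j$ be large enough that $s + je > e\,c(\rho)$, and lift $\gamma^{p^j}$
  to $g \in G_K^{s+je}$.  Then $\rho(g) = 1$.  As the upper breaks of
  $X_m/X$ are at most $b$, we have
  \[
    \psi_{X_m/X}(p^j s) \ge e(X_m/X)(p^j s - b).
  \]
  So \eqref{lower} yields $\nu(ga-a) \ge \nu(a) + p^j s - b$ for all $a \in
  X_\infty$.  The vectors $f_i = \varphi(y_i)$ form a $Q$-basis of $M$, are
  killed by $\nabla$, and satisfy
  \begin{equation} \label{gain}
    w(\delta^{p^j} f_i) = p\, w(\delta^{p^j} y_i) \ge p^{j+1} s - O(1).
  \end{equation}
  For $a \in Q$, we have
  \[
    \delta^{p^j}(a f_i) = \delta^{p^j}(a) f_i +
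    \gamma^{p^j}(a)\, \delta^{p^j} f_i.
  \]
  The first statement now follows from \eqref{taylor} and \eqref{gain}.

  Let $w'$ be the minimum of the valuations of the coordinates in the basis
  $f_i$.  The same formulas show that, for a fixed large $j$, the operator
  $\delta^{p^j}$ raises $w'$ by at least $p^j s$.  Since $w - w'$ is bounded
  and $\delta$ does not lower $w$, the second statement follows upon
  dividing $N$ by $p^j$ with remainder.
\end{proof}

We now remove the dependence on $b$.  The argument is modeled on the
effective bounds of Dwork and Robba \cite{dr} for $p$-adic differential
equations.

\begin{proposition} \label{split}
  Every $y \in D$ can be written as $y = \sum_{i=0}^{p-1} x^i \varphi(z_i)$
  with $z_i \in D$ and
  \[
    w(x^i \varphi(z_i)) \ge w(y) - (n-1)s.
  \]
\end{proposition}

\begin{proof}
  Set $\delta_N = x^{-Ns}\delta^N$ and $\theta = \delta_1$.  Let $\Lambda$
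  be the $\oo$-span of all of the $\delta_N y$, and let $\Lambda_N$ be the
  span of $\delta_0 y, \ldots, \delta_{N-1} y$.  By Lemmas \ref{basis} and
  \ref{limit}, $\Lambda$ is a bounded submodule of $M$.  It is therefore
  free of rank at most $n$, and it is closed in $M$.

  For $a \in Q$ and $z \in M$, we have
  \begin{equation} \label{theta}
    \theta(az) = \gamma(a)\theta z + x^{-s}\delta(a) z, \qquad
    \theta \delta_N = \epsilon_N \delta_{N+1} +
    x^{-s}(\epsilon_N - 1)\delta_N,
  \end{equation}
  where $\epsilon_N = (x/\gamma x)^{Ns} \in 1 + x^s\oo$.  Noting
  \eqref{taylor}, we see that $\theta$ preserves $\Lambda$ and $x\Lambda$
  and maps $\Lambda_N$ into $\Lambda_{N+1}$.  We also see from \eqref{theta}
  that a $\theta$-stable $\oo$-submodule of $M$ is stable under every
  $\delta_N$.

  Since $\Lambda/x\Lambda$ has dimension at most $n$, there exists $N \le n$
  with $\delta_N y \in \Lambda_N + x\Lambda$.  Then $\Lambda_N + x\Lambda$
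  is $\theta$-stable and contains $y$, so it equals $\Lambda$.  By
  Nakayama's lemma, $\Lambda = \Lambda_n$.  As $\delta$ does not lower $w$,
  we conclude that
  \begin{equation} \label{lattice}
    w(z) \ge w(y) - (n-1)s \quad \text{for all } z \in \Lambda.
  \end{equation}

  The operator $\eta_j^{-1}\delta^{p^j}$ is a unit multiple of
  $\delta_{p^j}$, so it preserves $\Lambda$.  By Lemma \ref{limit}, so does
  $\nabla$.  Now $X_\infty = \bigoplus_{i=0}^{p-1} x^i X_\infty^p$, and
  $\nabla$ acts on the $i$th summand as multiplication by $i$.  The
  projection onto that summand is $1 - (\nabla - i)^{p-1}$.  Applied to $y$,
  it gives an element of $D \cap \Lambda$ of the form $x^i\varphi(z_i)$, and
  $z_i \in D$ by the injectivity of $\varphi$.  The proposition follows from
  \eqref{lattice}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
  Let $a \in X_\infty$ be a coefficient of an entry of some $y \in D$.
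  Applying Proposition \ref{split} repeatedly, we find that
  \[
    \nu_j(a) \ge w(y) - (n-1)s(1 + p + \cdots + p^{j-1}).
  \]
  Set $l = \lceil \log_p n \rceil$.  By Lemma \ref{criterion}, $G_X^v$ fixes
  $a$ for $v > p(n-1)s/(p-1)$, and so for $v > p^{l+1}s$.  If $g \in G_X$
  fixes the coefficients of $y_1,\ldots,y_n$, then $\rho(g)y_i = y_i$ for
  all $i$, and hence $\rho(g) = 1$.  By \eqref{fon} and Lemma \ref{tower},
  $\rho$ is therefore trivial on $G_X \cap G_K^v$ for $v > s + (l+1)e$.

  For such $v$, the restriction of $\rho$ to $G_K^v$ factors through
  $\Gamma^v$.  Its image is finite, as $c(\rho)$ is finite.  A matrix of
  $p$-power order in $GL_n(\fp[[t]])$ is unipotent, so its order divides
  $p^l$.  Since $p^l\Gamma^v = \Gamma^{v+le}$, we see that $\rho$ is trivial
  on $G_K^{v+le}$.  Thus $c(\rho) \le p/(p-1) + 2l + 1 \le 2l+3$.
\end{proof}

\section{Homomorphisms of Galois groups} \label{homs}

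We prove the theorem of the introduction in a slightly more general form.
Let $K$ and $K'$ be $p$-adic fields.  Let $\Omega'$ be a Galois extension of
$K'$ which has no cyclic extension of degree $p$, and let $G' =
\Gal(\Omega'/K')$.  For $K' \subseteq L' \subseteq \Omega'$, every
continuous homomorphism from $G_{L'}$ to a pro-$p$ group then factors
through $\Gal(\Omega'/L')$.

\begin{theorem} \label{rigid}
  Let $\alpha \colon G_K \to G'$ be a continuous homomorphism that is
  nontrivial on wild inertia.  The following are equivalent.
  \begin{enumerate}
    \item[a.] There is a $\qp$-embedding $\sigma \colon \Omega' \to \bar K$
    with $\sigma \circ \alpha(g) = g \circ \sigma$ for all $g \in G_K$.
    \item[b.] For every $v$, there exists $u$ with
    $\alpha(G_K^u) \subseteq (G')^v$.
    \item[c.] A closed subgroup $H$ of $G'$ has perfectoid fixed field
    whenever $\alpha^{-1}(H)$ does.
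    \item[d.] If $H$ is open in $G'$ and $\rho \colon H \to GL_2(\fp[[t]])$
    is continuous of finite conductor, then the representation
    $\rho \circ \alpha$ of $\alpha^{-1}(H)$ has finite conductor.
  \end{enumerate}
  When these hold, $\alpha$ is open and $\sigma$ is unique.
\end{theorem}

If (a) holds, then $\sigma(K') \subseteq K$ and $\alpha$ is a restriction
map, so (b) follows from \eqref{herbrand}.  Condition (c) says that
$\alpha^{-1}(H)$ contains some $G_K^u$ whenever $H$ contains some $(G')^v$,
so it is equivalent to (b).  By \eqref{herbrand} again, (b) implies (d).
Until the proof is complete, we assume (d).

\begin{lemma} \label{uniform}
  Let $H$ be an open subgroup of $G'$, and let $\chi \colon H \to \z/p^r\z$
  be a character with $c(\chi) < 1/12$.  Then the character $\chi \circ
  \alpha$ of $\alpha^{-1}(H)$ has $c(\chi \circ \alpha) \le 5$.
\end{lemma}

\begin{proof}
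  Apply Proposition \ref{exist} over the fixed field of $H$.  The resulting
  $\rho$ has pro-$p$ image, so it factors through $H$.  By (d) and Theorem
  \ref{gap}, we have $c(\chi\circ\alpha) \le c(\rho \circ \alpha) \le 5$.
\end{proof}

Let $\Omega \subseteq \bar K$ be the fixed field of $\ker\alpha$.  We write
$v_p$ for the valuation with $v_p(p) = 1$.

\begin{proposition} \label{open}
  The image of $\alpha$ is open.
\end{proposition}

\begin{proof}
  Suppose that the fixed field $M'$ of $\alpha(G_K)$ is infinite over $K'$.
  We first show that $M'$ is perfectoid.  If it is not, then the differents
  of its finite subextensions are bounded, by \eqref{different}.  So every
  sufficiently large finite subextension $L'$ has $v_p(\dif_{L''/L'}) < 1/2$
  for all finite $L''/L'$ inside $M'$.  Let $e$ and $f$ be the absolute
  ramification index and residue degree of $L'$.  A cyclic extension of $L'$
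  of degree $p$ with break $b \ge e$ has
  \[
    v_p(\dif) = \frac{(p-1)(b+1)}{pe} > \frac{1}{2}.
  \]
  By class field theory, every character in the kernel of
  \[
    \Hom(G_{L'},\z/p\z) \to \Hom(G_{M'},\z/p\z)
  \]
  is thus trivial on $1 + p\oo_{L'}$.  The image of $1+p\oo_{L'}$ in
  $L'^{\times}/L'^{\times p}$ has dimension at least $f$ times the number of
  integers $i$ prime to $p$ with $e \le i < pe/(p-1)$.  This product tends
  to infinity with $ef$, so $\Hom(G_{M'},\z/p\z)$ is infinite.  But this
  group equals $\Hom(\alpha(G_K),\z/p\z)$, which is finite.  Hence $M'$ is
  perfectoid.

  As $\Omega/K$ is wildly ramified, there exist a finite subextension $L$
  and a character $\chi_1 \colon \alpha(G_L) \to \z/p\z$ with $\chi_1 \circ
  \alpha$ ramified.  The fixed field $N'$ of $\alpha(G_L)$ contains $M'$, so
  it is perfectoid.  For a finite subextension $L'$ of $N'/K'$ and $v > 0$,
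  the index $[G_{L'}^v : G_{L'}^v \cap G_{N'}]$ is then infinite, since an
  open subgroup of $G_{L'}^v$ contains $G_{L'}^u$ for large $u$.  In
  particular, $p^\infty$ divides $[N':\qp]$, so $H^2(G_{N'},\z/p\z) = 0$.

  Fix $r \ge 1$.  We may lift $\chi_1$ to a character $\chi_r \colon G_{N'}
  \to \z/p^r\z$ and extend this to $G_{L'}$ for some finite subextension
  $L'$.  Choose $v > 0$ with $\chi_r(G_{L'}^v) = 0$.  For a finite extension
  $L''$ of $L'$ in $N'$, equation \eqref{herbrand} gives
  \[
    c(\chi_r|_{G_{L''}}) \le \frac{\psi_{L''/L'}(v)}{e_{L''}} \le
    \frac{v}{e_{L'}\,[G_{L'}^v : G_{L'}^v \cap G_{L''}]}.
  \]
  For $L''$ large enough, this is less than $1/12$, and moreover
  $\alpha^{-1}(\Gal(\Omega'/L'')) = G_L$.  Lemma \ref{uniform} now shows
  that $\chi_r \circ \alpha$, viewed as a character of $L^{\times}$, is
  trivial on $1 + p^6\oo_L$.  On the other hand, it maps $\oo_L^{\times}$
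  onto $\z/p^r\z$, since $\chi_1\circ\alpha$ is ramified.  For large $r$,
  this is impossible.
\end{proof}

Replacing $K'$ by the fixed field of the image, we may assume that $\alpha$
is surjective.  We use it to identify $G = \Gal(\Omega/K)$ with $G'$.  For
an open subgroup $H$ of $G$, we write $L$ and $L'$ for its fixed fields in
$\Omega$ and $\Omega'$.  The next step follows Mochizuki
\cite{mochizuki, topics}.

\begin{lemma} \label{additive}
  There is a $G$-equivariant $\qp$-linear map $f \colon \Omega \to \Omega'$
  with $f(L) = L'$ for every $H$ and
  $f(\oo_{\Omega}) \subseteq p^{-9}\oo_{\Omega'}$.  Furthermore, a
  continuous homomorphism $H \to \qp$ that is ramified over $L'$ is ramified
  over $L$.
\end{lemma}

\begin{proof}
  By class field theory, $\alpha$ induces a surjection $\alpha_L$ from the
  pro-$p$ completion of $L^{\times}$ to that of $L'^{\times}$.  Let $U'$ be
  the group of units $u$ of $L'$ with $v_p(u-1) \ge 1/12$.  A character of
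  $p$-power order that is trivial on $U'$ has $c < 1/12$.  Lemma
  \ref{uniform} therefore implies that
  \[
    \alpha_L(1 + p^6\oo_L) \subseteq U'.
  \]
  After tensoring with $\qp$, the units have codimension $1$ in each of the
  two completions.  As $\alpha_L$ is surjective, $\alpha_L(1+p^6\oo_L)$ must
  be open in $U'$.  This proves the last statement.

  Let $f_L \colon L \to L'$ be the $\qp$-linear map given on $p^6\oo_L$ by
  \[
    f_L(z) = \log \alpha_L(\exp z).
  \]
  It is surjective by what we have just seen.  Since $i/12 - v_p(i) \ge -3$
  for all $i \ge 1$, we have $\log U' \subseteq p^{-3}\oo_{L'}$, and so
  $f_L(\oo_L) \subseteq p^{-9}\oo_{L'}$.  Under the reciprocity map, an
  inclusion of fields corresponds to the transfer, and the Galois action
  corresponds to conjugation.  Both commute with the surjection $\alpha$.
  Hence the $f_L$ are the restrictions of a single equivariant map $f$.
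\end{proof}

The bound in Lemma \ref{additive} allows us to extend $f$ continuously to
the completions $\hat\Omega \subseteq C$ and $\hat\Omega' \subseteq C'$,
where $C$ and $C'$ are the completed algebraic closures of $K$ and $K'$.

We recall from Tate \cite[\S 3]{tate} that $H^1(G_L,C)$ is one-dimensional
over $L$, and that the class $[\lambda]$ of a continuous homomorphism
$\lambda \colon G_L \to \qp$ is nonzero exactly when $\lambda$ is ramified.
As these homomorphisms form a $\qp$-vector space of dimension $[L:\qp]+1$,
every class is of the form $[\lambda]$.  The same holds over $L'$.  We also
recall that the fixed field of $G_{\Omega}$ in $C$ is $\hat\Omega$
\cite{ax}, and likewise for $\Omega'$.

\begin{proof}[Proof of Theorem \ref{rigid}]
  It remains to deduce (a) and the uniqueness of $\sigma$ from (d).  Let $B$
  be the set of $a \in \Omega$ for which there exists $a' \in \Omega'$ with
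  \begin{equation} \label{mult}
    f(az) = a' f(z) \quad \text{for all } z \in \Omega.
  \end{equation}
  Then $B$ is a $G$-stable $\qp$-subalgebra of $\Omega$, hence a field.  As
  $f \ne 0$, the element $a'$ is determined by $a$, and $a \mapsto a'$ is a
  $G$-equivariant homomorphism of $\qp$-algebras $B \to \Omega'$.  We claim
  that it is surjective.  Its inverse is then the desired embedding $\sigma$.

  Let $a' \in L'$ for some $H$.  Fix $\lambda_0 \colon H \to \qp$ that is
  ramified over $L'$, and hence over $L$.  Choose $\lambda \colon H \to \qp$
  with $[\lambda] = a'[\lambda_0]$ in $H^1(G_{L'},C')$, and define $a \in L$
  by $[\lambda] = a[\lambda_0]$ in $H^1(G_L,C)$.  There exists $y \in C$ with
  \[
    gy - y = \lambda(g) - a\lambda_0(g)
  \]
  for all $g \in G_L$.  It is fixed by $G_\Omega$, so $y \in \hat\Omega$.
  Let $z \in \Omega$, and let $H_1$ be its stabilizer in $H$, with fixed
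  field $L_1'$ in $\Omega'$.  Multiplying by $z$ and applying $f$, we obtain
  \[
    g f(zy) - f(zy) = \lambda(g) f(z) - \lambda_0(g) f(az)
  \]
  for $g \in H_1$.  Thus $(a'f(z) - f(az))[\lambda_0] = 0$ in
  $H^1(G_{L_1'},C')$.  Since $\lambda_0$ remains ramified over $L_1'$, this
  proves \eqref{mult} and the claim.

  Finally, any $\sigma$ as in (a) preserves $v_p$, so it extends to
  $\hat\Omega'$.  The cocycle $\lambda - a'\lambda_0$ is the coboundary of
  an element of $\hat\Omega'$.  Applying $\sigma$, we find that $[\lambda] =
  \sigma(a')[\lambda_0]$ in $H^1(G_L,C)$, and so $\sigma(a') = a$.
\end{proof}

For isomorphisms, the conclusion takes the following symmetric form.

\begin{corollary} \label{isom}
  Let $\alpha$ be an isomorphism of profinite groups $G_K \to G_{K'}$ or
  $G_K(p) \to G_{K'}(p)$, and let $M \mapsto M'$ be the induced bijection on
  subextensions.  Then exactly one of the following holds.
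  \begin{enumerate}
    \item[a.] The map $\alpha$ is induced by an isomorphism of fields that
    carries $K'$ onto $K$.  In particular, it preserves every ramification
    group.
    \item[b.] There are Galois extensions $M_1$ and $M_2$ of $K$ such that
    $M_1$ and $M_2'$ are perfectoid, while $M_1'$ and $M_2$ have finite
    conductor.
  \end{enumerate}
\end{corollary}

\begin{proof}
  The two statements clearly exclude each other.  Suppose that $\alpha$
  satisfies condition (b) of Theorem \ref{rigid}, and let $\sigma$ be the
  resulting embedding.  Comparing the $\zp$-ranks of the abelianizations, we
  see that $[K:\qp] = [K':\qp]$, so $\sigma(K') = K$ and the first
  alternative holds.  The same is true if $\alpha^{-1}$ satisfies that
  condition.  If neither does, we may take $M_1'$ and $M_2$ to be the fixed
  fields of suitable ramification groups.
\end{proof}

For example, if $p$ is odd, then $G_{\qp}(p)$ is a free pro-$p$ group of
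rank $2$.  Every automorphism of this group that is not inner carries some
extension of $\qp$ of finite conductor to a perfectoid one.

\end{document}
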